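\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\dk}{\frac{dk}{(2\pi)^3}}
\newcommand{\one}{\mathbf{1}}

\title{The reduced density matrices of a dilute Bose gas\\
to Lee-Huang-Yang order in the thermodynamic limit}
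\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a three-dimensional Bose gas with a repulsive interaction of finite range, hard spheres included, we compute all reduced density matrices of the ground state in the thermodynamic limit, with pointwise errors $o(\sqrt{\rho\fa^3})$. The particles may be at any mutual distance, and the kernels are determined up to any fixed number of healing lengths from the diagonal. The leading term is built from the zero energy scattering solution of the $n$-body problem. The correction, of relative order $\sqrt{\rho\fa^3}$, is explicit and universal. Special cases are the pair distribution function to Lee-Huang-Yang order, the first correction to Tan's contact, and the three-body enhancement factor $1+64\sqrt{\rho\fa^3/\pi}$ of Kagan, Svistunov and Shlyapnikov.
\end{abstract}

\section{Introduction}

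We study $N$ bosons on the torus $\Lambda=\bR^3/L\mathbb Z^3$, with Hamilton operator
\begin{equation}
H_N=\sum_{j=1}^N-\Delta_{X_j}+\sum_{i<j}^N V(X_i-X_j).
\end{equation}
The potential $V$ is radial and non-negative. We assume that, for some $0\le R_0\le R$, it equals $+\infty$ for $|x|<R_0$, vanishes for $|x|>R$, and belongs to $L^3$ in between. Let $f$ solve $(-\Delta+\frac12V)f=0$ with $f\to1$ at infinity. Then $f(x)=1-\fa/|x|$ for $|x|\ge R$, and we assume that the scattering length $\fa$ is positive.

In the thermodynamic limit $N,L\to\infty$ at fixed density $\rho=N/L^3$, the ground state energy $E_N$ was predicted in \cite{LHY,W} to satisfy
\begin{equation}\label{eq:Wu}
\lim\frac{E_N}{N}=4\pi\fa\rho\Big[1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}
+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho\fa^3\log(\rho\fa^3)+\dots\Big].
\end{equation}
The first term was established in \cite{Dy,LY}. For the second, see \cite{FS1,FS2} (lower bounds) and \cite{YY,BCS,BBCOS1,BBCOS2} (upper bounds). Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS} derived the third term in the Gross-Pitaevskii regime, where $L$ is comparable with the healing length $(\rho\fa)^{-1/2}$. In the thermodynamic limit it was obtained as an upper bound in \cite{BOSS}.

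These results rest on a picture of the ground state, in which few-body scattering at distances of order $\fa$ is combined with Bogoliubov's theory \cite{Bo} at the healing length. In \cite{COSS}, for instance, the logarithm is produced by correlations among three particles. The picture makes predictions about the state itself. Lee, Huang and Yang \cite{LHY} computed the pair distribution function. Kagan, Svistunov and Shlyapnikov \cite{KSS} computed the probability of finding three particles close together, which is measured through recombination rates \cite{Ha}. The aim of this paper is to prove such predictions.

Much less is known about the state than about its energy. In the Gross-Pitaevskii regime the spectral gap yields a norm approximation \cite{BBCS}. In the thermodynamic limit, the closest results are the recent preprints \cite{O1,O2}, which treat condensation and the one-particle momentum distribution of hard spheres. Lieb's approach \cite{Li,CJL} gives access to correlation functions, but it starts from a factorization hypothesis. We know of no earlier pointwise result at Lee-Huang-Yang order for two or more particles. Such a result cannot hold for all states with the correct energy. Indeed, an excess energy $o(\rho^{3/2})$ per particle is enough to change the three-particle density at distances of order $\fa$ by a factor of order one.

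Let $\Psi\ge0$ be a normalized bosonic ground state. For $x,y\in\Lambda^n$ we define the $n$-particle reduced density matrix and the $n$-point correlation function by
\[
\gamma_n(x;y)=\frac{N!}{\rho^n(N-n)!}\int_{\Lambda^{N-n}}\Psi(x,X)\Psi(y,X)\,dX,
\qquad g_n(x)=\gamma_n(x;x).
\]
The zero energy scattering solution of $n$ particles in $\bR^3$ is the decreasing limit
\[
\ph_n=\lim_{t\to\infty}e^{-tH_n}1\qquad\text{on }\bR^{3n}.
\]
Thus $\ph_1=1$ and $\ph_2(x_1,x_2)=f(x_1-x_2)$. Finally, we set
\[
S(k)=\frac{|k|}{\sqrt{k^2+16\pi\fa\rho}},\qquad
\mathsf h(k)=S(k)-1+\frac{8\pi\fa\rho}{k^2},\qquad
\mathsf n(k)=\frac{(1-S(k))^2}{4S(k)}.
\]
Here $S$ and $\mathsf n$ are Bogoliubov's structure factor and momentum distribution. They enter our result through
\[
\mathcal H_n(x)=\frac1\rho\sum_{i<j}\int\mathsf h(k)e^{ik\cdot(x_i-x_j)}\dk,\qquad
\mathcal P_n(x;y)=\frac1\rho\int\mathsf n(k)\Big|\sum_{i=1}^n\big(e^{ik\cdot x_i}-e^{ik\cdot y_i}\big)\Big|^2\dk .
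\]
Both functions are $\cO(\sqrt{\rho\fa^3})$, and they depend on $V$ only through $\fa$.

\begin{theorem}\label{thm:main}
Let $V$ be as above. There is $\delta>0$ with the following property. For every $n\ge1$ and $M>0$, there is $C>0$ such that, if $\rho$ is small enough and $L\ge L_0(\rho)$,
\begin{equation}\label{eq:main}
\Big|\gamma_n(x;y)-\ph_n(x)\ph_n(y)\Big[1+\frac{\mathcal H_n(x)+\mathcal H_n(y)-\mathcal P_n(x;y)}2\Big]\Big|\le C(\rho\fa^3)^{1/2+\delta}
\end{equation}
for all $x,y$ with $|x_i|\le L/8$ and $|x_i-y_i|\le M\rho^{-1/2}$, $i=1,\dots,n$.
\end{theorem}

{\it Remarks.}
\begin{itemize}
\item[1)] On the diagonal, \eqref{eq:main} says that $g_n=\ph_n^2(1+\mathcal H_n)$ up to the stated error, at all distances. This holds for every ground state, since $|\Psi|$ is again one. Where $\ph_n$ is not small, it gives the superposition rule $g_n/\ph_n^2\simeq\prod_{i<j}(g_2/\ph_2^2)(x_i,x_j)$, accurate through Lee-Huang-Yang order.
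\item[2)] If all mutual distances are $o(\rho^{-1/2})$, the identity $\int_0^\infty\big(t^3(1+t^2)^{-1/2}-t^2+\frac12\big)dt=\frac23$ yields
\[
g_n(x)=\ph_n(x)^2\Big[1+\binom n2\frac{64}{3\sqrt\pi}\sqrt{\rho\fa^3}\Big]+o(\sqrt{\rho\fa^3}).
\]
For $n=2$, this identifies Tan's contact \cite{Ta,WC} as $16\pi^2\fa^2\rho^2\big(1+\frac{64}{3\sqrt\pi}\sqrt{\rho\fa^3}+\dots\big)$. For $n=3$, it is the prediction of \cite{KSS}.
\item[3)] Because of the restriction on $x_i-y_i$, Theorem \ref{thm:main} does not imply condensation in the thermodynamic limit. The proof does not use condensation either. It contains a new derivation of the Lee-Huang-Yang lower bound, see \eqref{eq:coercive}, but it does not reach the third term in \eqref{eq:Wu}.
\item[4)] The proof has two parts. First, we expand the identity $\Psi=e^{-\tau(H_N-E_N)}\Psi$ in collision trees, for a time $\tau$ slightly shorter than $1/\rho$. This shows that $\gamma_n$ is, to the required precision, $\ph_n\otimes\ph_n$ times a smooth function. It therefore suffices to study smeared fields. Second, we complete a square in the kinetic energy, with a vector field depending on a truncation of the smeared density. The remainders control the large density fluctuations, the covariance and $\nabla\Psi$.
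\item[5)] Several tools are classical. Path expansions of density matrices go back to Ginibre \cite{Gi}, at small activity. We use the interpolation of Brydges and Federbush \cite{BF}, and subsolution bounds in the spirit of \cite{HO}. Expansions below the healing length were applied to Jastrow trial states in \cite{BCGOPS}. Completing a square, there in the potential energy, is central to \cite{FS1}.
\end{itemize}

\section{Smeared fields and proof of Theorem \ref{thm:main}}

We write $\eta=\rho^{1/2}$, $\lambda=\log(1/\eta)$ and $e_0=4\pi\fa\rho$. Constants $C$ may depend on $V,n,M$ and on fixed exponents, but not on $\rho$, $L$, $\Psi$ or the positions. The notation $a\lesssim b$ means $a\le C\lambda^Cb$. A quantity is \emph{negligible} if it is $\cO(\eta^j)$ for every $j$. Terms vanishing as $L\to\infty$ at fixed $\rho$ are omitted. In particular, we identify decaying kernels with their periodizations and write momentum sums as integrals. Differences of points of $\Lambda$ are represented by their shortest vector.

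Two results on the energy are taken from the literature. One is a leading order bound, stated in Appendix \ref{app}. The other is \cite[Theorem 1.1]{BBCOS2}, valid for all measurable, even, compactly supported $V:\bR^3\to[0,\infty]$ with $\fa>0$. It gives $\delta_0>0$ such that, for small $\rho$ and large $L$,
\begin{equation}\label{eq:upper}
\frac{E_N}N\le e_{\rm LHY}+C\rho^{3/2+\delta_0},\qquad
e_{\rm LHY}=e_0\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho\fa^3}\Big).
\end{equation}

Recall that $E_N$ is also the lowest eigenvalue without symmetry restrictions. Moreover, $\Psi$ is translation invariant, because translations preserve each connected component of the set of allowed configurations, and on each component the ground state is unique. We denote by $\bE$ the expectation with respect to $\Psi^2$, and we put
\[
\Phi_n(x)=\Big(\frac{N!}{\rho^n(N-n)!}\Big)^{1/2}\Psi(x,\cdot),\qquad\text{so that}\quad
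\gamma_n(x;y)=\langle\Phi_n(x),\Phi_n(y)\rangle .
\]
By the radial equation, $f$ is Lipschitz, with $f\ge c>0$ if $R_0=0$ and $f(x)\ge c\min(1,|x|-R_0)$ otherwise. The following bounds are shown in Appendix \ref{app}.

\begin{prop}\label{prop:apri}
We have $E_{j+1}-E_j\le C\rho$ for $j<N$. For every $n$, $g_n\le C$ and $g_n(x)\le Cf(x_i-x_j)^2$ for $i\ne j$.
\end{prop}

Let $\omega=(\omega_1,\dots,\omega_n)$ be independent Brownian motions with generator $\Delta$, started at $x$, with expectation $\mathrm E$. Set
\[
Z_t=\exp\Big(-\int_0^t\sum_{i<j}V(\omega_i(s)-\omega_j(s))\,ds\Big).
\]
On the torus we define $\ph_n(x)=\mathrm EZ_{\lfloor L\rfloor}$. For the points in Theorem \ref{thm:main}, this differs from the previous definition by $\cO(L^{-1/2})$. We say that two paths \emph{collide} when their distance is at most $R$. If they start at distance $d$, they collide during $[0,L]$ with probability at most $C/(1+d)$. For $1\le s\le2L$, they collide during $[s-1,s]$ with probability at most $Cs^{-3/2}$. In particular,
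\begin{equation}\label{eq:cluster}
0\le\ph_n(x)\ph_{n'}(x')-\ph_{n+n'}(x,x')\le\sum_{i,j}\frac C{1+|x_i-x'_j|}.
\end{equation}

The next theorem, proven in Section \ref{sec:tree}, isolates the short scale structure of $\gamma_n$.

\begin{theorem}\label{thm:reg}
Let $0<\kappa\le1/5$ and $\eps=\eta^\kappa$. There is a smooth function $G_n(x;y)=G_n(y;x)$ such that, on all of $\Lambda^{2n}$ and for every multi-index $\nu$,
\[
|\gamma_n(x;y)-\ph_n(x)\ph_n(y)G_n(x;y)|\lesssim\eta\eps,\qquad
|\partial^\nu G_n|\le C_\nu(\eta/\eps^3)^{|\nu|}.
\]
\end{theorem}

To determine $G_n$, we smear over a length $r$ slightly below $\eps^3/\eta$. For $0<\alpha\le1/20$ let
\[
\vt=\eta^\alpha,\qquad r=\vt/\eta,\qquad \vs=(\rho r^3)^{-1}=\eta\vt^{-3},
\]
and let $G_n$ correspond to $\kappa=\alpha/4$. Fix a smooth radial $\chi:\bR^3\to[0,1]$ with $\chi(k)=1$ for $|k|\le1$ and $\chi(k)=0$ for $|k|\ge2$. Define $K$ by $\widehat K(k)=\chi(rk)$, and set $m=K*K$ and $\psi=\fa|\cdot|^{-1}*m$. The smeared density fluctuation and the smeared amplitude are
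\[
\zeta(x)=\frac1\rho\sum_{j=1}^NK(x-X_j)-1,\qquad \overline\Phi_n=K^{\otimes n}*\Phi_n .
\]
We denote by $D_n(M)$ and $\Delta_n(M)$ the suprema of $|G_n-1|$ and of $|\gamma_n-\ph_n\otimes\ph_n|$ over the set $\max_i|x_i-y_i|\le M/\eta$, with $D_0=0$. Then $D_n\le C$ and $\Delta_n\le D_n+C\eta$. Notice that $\Delta_n$ does not depend on $\alpha$.

\begin{lemma}\label{lm:smear}
All moments of $\zeta(x)$ are bounded. For all $x$, and for $\max_i|x_i-y_i|\le M/\eta$,
\begin{align}
G_n(x;x)={}&\bE\prod_{i=1}^n(1+\zeta(x_i))-\sum_{i<j}\Big(\frac m\rho-2\psi\Big)(x_i-x_j)\nonumber\\
&+\cO\big(\eta\vt^{1/5}+\vs D_n(0)+\vs D_{n-1}(0)\big),\label{eq:Gdiag}\\
2G_n(x;y)={}&G_n(x;x)+G_n(y;y)-\|\overline\Phi_n(x)-\overline\Phi_n(y)\|^2
+\cO\big(\eta\vt^{1/5}+\vs D_n(M+2)\big).\label{eq:Goff}
\end{align}
\end{lemma}

\begin{proof}
Let $W(z)=\sum_{i<j}(1-f)(z_i-z_j)$, so that $0\le1-\ph_n\le W$. Against the weight $|K^{\otimes n}(x-z)|dz$, the integral of $W$ is $\cO(r^{-1})$ and that of $W^2$ is $\cO(r^{-2})$.

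The integral of $|\ph_n-1+W|$ is also $\cO(r^{-2})$. Indeed, by inclusion-exclusion this function is bounded by a sum of probabilities that two different pairs collide. Apply the strong Markov property at the first collision of the earlier pair. The later pair contains an index $j$ not in the earlier one, and the integral over $z_j$ gives $C/r$. The remaining integrals give another $C/r$.

By Theorem \ref{thm:reg},
\[
\gamma_n=G_n+(\ph_n\otimes\ph_n-1)+(\ph_n\otimes\ph_n-1)(G_n-1)+\cO(\eta\vt^{1/5}).
\]
All moments of $K$ of positive order vanish, and $r\eta/\eps^3=\eps$. By Taylor's formula, smearing changes $G_n$ only negligibly. Since $m*(1-f)=\psi+\cO(r^{-3})$, we find
\begin{align*}
K^{\otimes n}*g_n(x)&=G_n(x;x)-2\sum_{i<j}\psi(x_i-x_j)+\cO(\eta\vt^{1/5}+D_n(0)/r),\\
\langle\overline\Phi_n(x),\overline\Phi_n(y)\rangle&=G_n(x;y)-\sum_{i<j}\big(\psi(x_i-x_j)+\psi(y_i-y_j)\big)+\cO(\eta\vt^{1/5}+D_n(M+2)/r).
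\end{align*}
The second line implies \eqref{eq:Goff}, because $1/r\le\vs$.

Next, expand $\bE\prod_i(1+\zeta(x_i))$ according to coincidences of particle labels. Distinct labels give $K^{\otimes n}*g_n$. A single coincidence gives $m(x_i-x_j)/\rho+\cO(\vs D_{n-1}(0)+\vs^2)$. By Prop.~\ref{prop:apri}, the other terms are $\cO(\vs^2)$. This proves \eqref{eq:Gdiag} and the moment bounds.
\end{proof}

The two expectations in Lemma \ref{lm:smear} are computed in Sections \ref{sec:dens} and \ref{sec:phase}. Let $\alpha_*=\min(1/20,\delta_0)$.

\begin{theorem}\label{thm:dens}
For $0<\alpha\le\alpha_*/16$, every $j\ge3$ and every $z\in\Lambda$,
\begin{gather}
\bE|\zeta(0)|^j\le C\eta\vt^{1/3},\label{eq:third}\\
\Big|\bE\,\zeta(z)\zeta(0)-\frac1\rho\int\widehat m(k)S(k)e^{ik\cdot z}\dk\Big|\le C\eta\vt.\label{eq:cov}
\end{gather}
\end{theorem}

\begin{theorem}\label{thm:phase}
For $0<\alpha\le\alpha_*/16$ we have $D_n(M)\le C\eta\vt^{-4}$. If $\max_i|x_i-y_i|\le M/\eta$, then
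\begin{equation}\label{eq:phase}
\|\overline\Phi_n(x)-\overline\Phi_n(y)\|^2=\mathcal P_n(x;y)+\cO(\eta\vt^{1/2}).
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\alpha=\alpha_*/16$. By Theorem \ref{thm:phase}, both errors in Lemma \ref{lm:smear} are $\cO(\eta\vt^{1/5})$. We expand the product in \eqref{eq:Gdiag}. The linear terms have mean zero. Terms of degree at least three are bounded by \eqref{eq:third} and H\"older's inequality. With \eqref{eq:cov} and $\widehat\psi=4\pi\fa\widehat m/k^2$, we obtain
\[
G_n(x;x)=1+\frac1\rho\sum_{i<j}\int\widehat m(k)\mathsf h(k)e^{ik\cdot(x_i-x_j)}\dk+\cO(\eta\vt^{1/5}).
\]
Since $|\mathsf h(k)|\le C\rho^2|k|^{-4}$, removing $\widehat m$ costs $\cO(\rho r)=\cO(\eta\vt)$. Now \eqref{eq:Goff}, \eqref{eq:phase} and Theorem \ref{thm:reg} give \eqref{eq:main}, with $\delta=\alpha/10$.
\end{proof}

\section{Tree expansion: proof of Theorem \ref{thm:reg}}\label{sec:tree}

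We use the two times $\tau=\lceil\eps^2/\rho\rceil$ and $\sigma=\lceil\eps^6/\rho\rceil$.

\subsection{Control of the few-body semigroup}

For integer $s$ let $d_s=Z_{s-1}-Z_s\ge0$. Then $\mathrm Ed_s\le Cs^{-3/2}$, and hence $\mathrm EZ_t=\ph_n+\cO(t^{-1/2})$.

Given $s$, let $\omega'$ be a second family of Brownian motions started at $x$. Up to time $s$ it is independent of $\omega$. Afterwards, each $\omega'_i$ is coupled to $\omega_i$ by reflection, and the two stay together once they meet. The whole path $\omega'$ is independent of $d_s$. Hence, for a path functional $F$ and integer $t$,
\begin{equation}\label{eq:couple}
\mathrm E[Z_tF]-\mathrm EZ_t\,\mathrm EF=-\sum_{s=1}^t\mathrm E\big[d_s(F(\omega)-F(\omega'))\big].
\end{equation}
Let $T_s\ge s$ be the time from which $\omega=\omega'$. Outside an event of negligible probability, $|\omega(s)-\omega'(s)|\le\lambda\sqrt s$. In that case, given the paths up to time $s$, the event $T_s>s+u$ has probability at most $C\lambda\sqrt{s/u}$.

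\begin{lemma}\label{lm:few}
There is an integral operator $P$, of norm at most $2$ on $L^\infty(\Lambda^n)$, such that for all bounded, permutation symmetric $F$,
\[
\|e^{-\tau H_n}F-\ph_n\,e^{\sigma\Delta}PF\|_\infty\lesssim\eta\eps\|F\|_\infty .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:couple} to $F(\omega(t))$. Since $\sum_{s\le t}s^{-3/2}\min(1,\sqrt{s/(t-s)})\lesssim t^{-1/2}$ for $t\le\tau$, we obtain, without any symmetry assumption,
\begin{equation}\label{eq:fewA}
\|e^{-tH_n}F-\ph_ne^{t\Delta}F\|_\infty\lesssim t^{-1/2}\|F\|_\infty .
\end{equation}
If $F$ is symmetric, with $|F|+|\nabla F|\le C$ and $|\nabla^2F|\le C/\tau$, we claim that
\begin{equation}\label{eq:fewB}
\|e^{-\sigma H_n}(\ph_nF)-\ph_ne^{\sigma\Delta}F\|_\infty\lesssim\sqrt\sigma/\tau .
\end{equation}
The function on the left is the covariance of $Z=Z_{\lfloor L\rfloor}$ and $F(\omega(\sigma))$. Lift the paths to $\bR^3$, and split $F$ into its first order Taylor polynomial at $x$ and a remainder $F_2$.

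For $s\le\sigma$, the conditional mean of $F_2(\omega(\sigma))$ at time $s$ differs from the mean by $\lesssim\sqrt{s\sigma}/\tau$, outside a negligible event. For $s>\sigma$ we use $|F_2(\omega(\sigma))|\lesssim\sigma/\tau$. Summing against $s^{-3/2}$ shows that $F_2$ contributes $\lesssim\sqrt\sigma/\tau$.

The linear part contributes $\sum_i\nabla_iF(x)\cdot z_i$, where $z_i=\mathrm E[Z(\omega_i(\sigma)-x_i)]$. Let $J\subset\{1,\dots,n\}$ be a group of points at distance $d$ from the others. If the interactions between $J$ and its complement are deleted from $Z$, the result is independent of the center of mass of $J$. Therefore $\sum_iz_i=0$ and, up to a negligible term, $|\sum_{i\in J}z_i|\lesssim\sqrt\sigma/(1+d)$.

Take a spanning tree of minimal length on $x_1,\dots,x_n$. Removing an edge $\{k,l\}$ leaves a component $J_{kl}\ni k$ at distance $|x_k-x_l|$ from its complement. Summation by parts gives
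\[
\sum_i\nabla_iF\cdot z_i=\sum_{\text{edges }\{k,l\}}(\nabla_kF-\nabla_lF)\cdot\sum_{i\in J_{kl}}z_i .
\]
By the symmetry of $F$, $|\nabla_kF-\nabla_lF|\le C\min(1,|x_k-x_l|/\tau)$. This proves \eqref{eq:fewB}.

Finally, let $t=\tau-\sigma$ and write $e^{-tH_n}F=\ph_ne^{t\Delta}F+\mathcal EF$. Apply \eqref{eq:fewB} to $e^{t\Delta}F$. Use \eqref{eq:fewA} once to bound $\mathcal EF$, and once to evolve it for the time $\sigma$. The claim follows with $P=e^{t\Delta}+\mathcal E$, because $\sqrt\sigma/\tau+(\sigma\tau)^{-1/2}\le C\eta\eps$.
\end{proof}

\subsection{The expansion}

We insert $\Psi=e^{\tau E_N}e^{-\tau H_N}\Psi$ into both factors of $\gamma_n$ and use the Feynman-Kac formula. There appear $2n$ \emph{roots}: $n$ paths on $[0,\tau]$ starting at the $x_i$, and $n$ paths on $[-\tau,0]$ starting backwards from the $y_i$. We denote their Wiener measure by $\bW_{x,y}$. The other $N-n$ paths live on $[-\tau,\tau]$. They are integrated against $\bW$, the two-sided Wiener measure with Lebesgue distributed position at time zero.

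Each pair of paths carries the factor $1-u_{ij}$, where $u_{ij}=1-\exp(-\int V(\omega_i-\omega_j)dt)\in[0,1]$ and the integral runs over their common times. Define
\[
\cM_j(z;z')=e^{2\tau E_N}\langle\Phi_j(z),e^{-2\tau H_{N-j}}\Phi_j(z')\rangle .
\]
This function is symmetric in $z$ and in $z'$. By Prop.~\ref{prop:apri}, $0\le\cM_j\le C_j$.

Initially we tag the roots, and then we iterate the following step. Multiply all $u_{ij}$ between tagged and untagged paths by a new parameter $t\in[0,1]$. Write the value at $t=1$ as the value at $t=0$ plus the integral of the derivative. At $t=0$, the untagged paths integrate to a function $\cM_j$ of the tagged endpoints. The derivative selects one tagged and one untagged path. We join them by an edge and tag the latter. By symmetry, its choice only produces the number of untagged paths.

After $\ell_*$ steps, $\gamma_n$ is a sum of terms of order $\ell=0,\dots,\ell_*-1$, plus a remainder. The term of order $\ell$ is a superposition, with total weight at most $C_\ell$, of integrals
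\begin{equation}\label{eq:term}
\rho^\ell\int d\bW_{x,y}\,d\bW^{\otimes\ell}\prod_{ij\in\cF}u_{ij}\prod_{ij\notin\cF}(1-t_{ij}u_{ij})\,\cM_{n+\ell}(\omega(\tau);\omega(-\tau)).
\end{equation}
Here $\cF$ is a forest with exactly one root in each tree, $t_{ij}\in[0,1]$, and $t_{ij}=1$ between roots. Dropping the interactions between tagged and untagged paths, we bound the remainder by $C\rho^{\ell_*}\max_\cF\int\prod_{ij\in\cF}u_{ij}$.

Call a path \emph{regular} if it moves by at most $\lambda$ on every unit time interval. Irregular paths have negligible probability. They also contribute negligibly to all integrals below. To see this, integrate the positions at time zero along $\cF$. The result is bounded by a polynomial in the diameters of the paths, and we conclude by Cauchy-Schwarz. For regular paths,
\begin{equation}\label{eq:edge}
u_{ij}\le\bar u_{ij}:=\sum_{t\in\mathbb Z}\one\big(|\omega_i(t)-\omega_j(t)|\le3\lambda\big),
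\qquad \sup_{\omega_i}\int\bar u_{ij}\,d\bW(\omega_j)\lesssim\tau,
\end{equation}
with the sum running over common times. Thus each edge gains a factor $\lesssim\rho\tau\le2\eps^2$. We fix $\ell_*$ so large that the remainder is $\cO(\eta^2)$.

The term of order zero is $(e^{-\tau H_n}\otimes e^{-\tau H_n})\cM_n$. We apply Lemma \ref{lm:few} in each variable. Up to an error $\lesssim\eta\eps$, we get $\ph_n\otimes\ph_n$ times $(e^{\sigma\Delta}P\otimes e^{\sigma\Delta}P)\cM_n$. The derivatives of this function are bounded by $C_\nu\sigma^{-|\nu|/2}$, as required.

\subsection{Control of the terms of positive order}

Let $\ell\ge1$. We simplify \eqref{eq:term} in two steps, and then prove smoothness.

\smallskip
{\it Step 1.} We delete the factors $1-t_{ij}u_{ij}$ for which $i,j$ lie in different trees and are not both roots. Each deletion costs at most $C\rho^\ell\int\bar u_{ij}\prod_{\cF}\bar u$. The graph $\cF\cup\{ij\}$ contains a chain joining two roots through $j'\ge1$ further vertices. All vertices outside this chain are integrated with \eqref{eq:edge}.

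Fix the times $t_0,\dots,t_{j'}$ on the edges of the chain. The first $j'$ constraints confine the intermediate paths, each to a volume $C\lambda^3$. The last constraint concerns a Gaussian vector whose variance is proportional to
\[
|t_0|+|t_1-t_0|+\dots+|t_{j'}-t_{j'-1}|+|t_{j'}|\ \ge\ \max_a|t_a| .
\]
It thus holds with probability $\lesssim(1+\max_a|t_a|)^{-3/2}$. The sum over the times is $\lesssim\tau^{j'-1/2}$. The total error is therefore $\lesssim(\rho\tau)^\ell\tau^{-1/2}\lesssim\eta\eps$.

\smallskip
{\it Step 2.} What remains has the form $\int Z^+Z^-\cG\,d\bW_{x,y}$. Here $Z^\pm$ are the weights $Z_\tau$ of the forward and backward roots, and $\cG$ is $\rho^\ell$ times the integral over the other paths. For regular roots, $\cG\lesssim\rho\tau$. If two regular families of roots agree outside $[0,u]$, with $1\le u<\tau$, then
\begin{equation}\label{eq:lip}
|\cG(\omega)-\cG(\omega')|\lesssim\rho u .
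\end{equation}
Indeed, the endpoints agree. A factor linking a root $i$ to a vertex $j$ of its tree changes only if $\omega_j$ collides with $\omega_i$ or $\omega_i'$ during $[0,u]$. We use this condition in place of the edge from $j$ to its parent. The result is again a forest, in which one edge gives $\rho u$ instead of $\rho\tau$.

We apply \eqref{eq:couple} to the forward roots, with the backward ones fixed. The conditional mean of $\min(T_s,\tau)$ is $\lesssim\sqrt{s\tau}$. By \eqref{eq:lip}, replacing $Z^+$ by its mean costs
\[
\lesssim\sum_{s\le\tau}s^{-3/2}\rho\sqrt{s\tau}\lesssim\eta\eps .
\]
We then treat $Z^-$ in the same way. The two means equal $\ph_n(x)$ and $\ph_n(y)$ up to $\cO(\tau^{-1/2})$. Hence \eqref{eq:term} equals $\ph_n(x)\ph_n(y)\int\cG\,d\bW_{x,y}$, up to an error $\lesssim\eta\eps$.

\smallskip
{\it Step 3.} To move the starting point of a root by $a\in\bR^3$, we shift all paths of its tree by $a(1-|t|/\tau)$. This preserves the endpoints and every pair factor in $\cG$. By the Cameron-Martin formula, it multiplies each half of each shifted path by
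\[
\exp\Big(\frac{a\cdot(\omega(\pm\tau)-\omega(0))}{2\tau}-\frac{a^2}{4\tau}\Big).
\]
The displacements are at most $\lambda\sqrt\tau$, outside a negligible event. Differentiating at $a=0$, we find $|\partial^\nu\int\cG\,d\bW_{x,y}|\lesssim\eps^2\tau^{-|\nu|/2}$.

We define $G_n$ by summing the smooth functions from all orders and symmetrizing in $x,y$. This proves Theorem \ref{thm:reg}.

\section{Density fluctuations: proof of Theorem \ref{thm:dens}}\label{sec:dens}

Throughout this section, $0<\alpha\le\alpha_*$. For translation covariant random fields we write $\langle\xi,\xi'\rangle=\bE\,\xi(0)\xi'(0)$ and $\|\xi\|^2=\langle\xi,\xi\rangle$. Real even Fourier multipliers are self-adjoint for this product, with norm bounded by their supremum. We abbreviate $g_2(x)=g_2(0,x)$. If $\Theta$ is a multiplier and $\Theta\widehat m$ has the integrable kernel $\mathsf k$, then
\begin{equation}\label{eq:var}
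\langle\zeta,\Theta\zeta\rangle=\frac1\rho\int\Theta\widehat m\dk+\int\mathsf k(x)(g_2(x)-1)dx .
\end{equation}

\subsection{Control of the short range vector field}

For $|x|>R_0$ define
\[
q=\nabla\log f+p,\qquad p=\nabla\psi-(1-\chi(x/r))\nabla\Big(\log f+\frac\fa{|x|}\Big).
\]
For $|x|\ge2r$, $q$ coincides with $q_0=\nabla(\psi-\fa/|x|)$. For $2R\le|x|\le2r$, we have $q-q_0=\cO(|x|^{-3})$. The function $(1-\widehat m)/k^2$ is smooth, so $q_0$ decays rapidly beyond the scale $r$. Thus
\begin{equation}\label{eq:q}
f(x)|q(x)|\le C_j(1+|x|)^{-2}(1+|x|/r)^{-j}\qquad\text{for all }j .
\end{equation}
By the scattering equation,
\[
v:=\tfrac12V-\nabla\cdot q-|q|^2=-\nabla\cdot p-2p\cdot\nabla\log f-|p|^2=:4\pi\fa m+v_1 .
\]
Using $|p|\le C\min(|x|r^{-3},|x|^{-2})$, we find $f|v_1|\le C(1+|x|)^{-1}(r+|x|)^{-3}$. The divergence term in $v_1$ integrates to zero. Therefore, up to $\cO(r^{-2})$,
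\begin{equation}\label{eq:v1}
\int_{|x|>2R}v_1=\int\Big(2\nabla\psi\cdot\nabla\frac\fa{|x|}-|\nabla\psi|^2\Big)
=(4\pi\fa)^2\int\frac{2\widehat m-\widehat m^2}{k^2}\dk .
\end{equation}

Let $Q_i=\sum_{j\ne i}q(X_i-X_j)$. Let $b$ be a smooth translation covariant vector field, depending on the configuration in a symmetric and Lipschitz way. Define
\[
I(b)=\frac1N\sum_i\big\|\nabla_i\Psi-(Q_i+b(X_i))\Psi\big\|_{L^2}^2\ \ge0 .
\]
Expanding the square and integrating by parts, we obtain
\begin{equation}\label{eq:square}
\frac{E_N}N=I(b)+\rho\int vg_2-\cT(q)+\cJ(b),
\end{equation}
where
\begin{align*}
\cT(\tilde q)&=\rho^2\iint q(x)\cdot\tilde q(y)\,g_3(0,x,y)\,dxdy,\\
\cJ(b)&=-\frac1N\,\bE\sum_i\Big[\nabla_{X_i}\cdot\big(b(X_i)\big)+|b(X_i)|^2+2Q_i\cdot b(X_i)\Big].
\end{align*}
If $R_0>0$, the identity holds first for functions supported away from the cores. It extends to $\Psi$ because $f^{-2}$ is form bounded, by Hardy's inequality.

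\begin{lemma}\label{lm:short}
We have
\[
\rho\int vg_2-\cT(q)=e_0+e_0\|\zeta\|^2+c_0+\cO\big(\rho\lambda\eta\vt+\rho\vt^2(\Delta_2(0)+\Delta_3(0))\big),
\]
where
\[
c_0=\frac1\rho\int\Big(e_0^2\,\frac{2\widehat m-\widehat m^2}{k^2}-e_0\widehat m\Big)\dk=\cO(\rho\vs).
\]
\end{lemma}

\begin{proof}
We evaluate $\int mg_2$ with \eqref{eq:var}. By Prop.~\ref{prop:apri}, $\int v_1g_2$ differs from \eqref{eq:v1} by $\cO(r^{-2}+\Delta_2(0)/r)$.

In $\cT(q)$, the region where $|x|\le2R$ or $|y|\le2R$ contributes $\cO(\rho^2r)$, since $g_3(0,x,y)\le Cf(x)f(y)$. Elsewhere we may replace $g_3$ by $g_3-1$, because $q$ is odd. By \eqref{eq:cluster},
\[
|g_3-1|\le C\big(|x|^{-1}+|y|^{-1}+|x-y|^{-1}\big)+\Delta_3(0).
\]
With \eqref{eq:q}, this gives $|\cT(q)|\le C\rho^2(\lambda r+r^2\Delta_3(0))$. It remains to note that $\rho r=\eta\vt$ and $\rho r^2=\vt^2$.
\end{proof}

All moments of $\zeta$ are bounded. Hence $\bE|\zeta|^j\le\vt^{-1}\|\zeta\|^2$ for $j\ge2$, up to a negligible term. Then \eqref{eq:Gdiag} gives $D_n(0)\le C(\vs+\vt^{-1}\|\zeta\|^2)$. Combining this with \eqref{eq:upper}, Lemma \ref{lm:short} and \eqref{eq:square} for $b=0$, we get
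\[
I(0)+e_0\|\zeta\|^2\le C\rho\vs+C\rho\vt\|\zeta\|^2 .
\]
The last term can be absorbed, and so
\begin{equation}\label{eq:first}
I(0)\le C\rho\vs,\qquad\|\zeta\|^2\le C\vs,\qquad D_n(0)\le C\eta\vt^{-4}.
\end{equation}
Since $\Delta_n$ does not depend on $\alpha$, and $\alpha$ may be arbitrarily small, we conclude that
\begin{equation}\label{eq:rough}
\Delta_n(0)\le C\eta^{1-\beta}\qquad\text{for every }\beta>0 .
\end{equation}
From now on we use \eqref{eq:rough} with $\beta=\alpha/10$. The error in Lemma \ref{lm:short} is then $\cO(\rho\eta\vt^{1/2})$. By \eqref{eq:var} and \eqref{eq:rough}, the bound $\|\zeta\|^2\le C\vs$ persists if $r$ is changed by a constant factor.

\subsection{Control of the long range vector field}

Let $\theta=\eta^{1/4}$, so that $\theta\le\vt^5$. We split
\[
\zeta=\zeta_<+\zeta_>,\qquad\zeta_<=\max(-\theta,\min(\zeta,\theta)).
\]
We call a multiplier \emph{admissible} if it has the form $A=A_0+\cos(k\cdot z)A_1$, where $A_0,A_1$ are real and even, vanish for $|k|\le\eta\vt^4$, and satisfy
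\[
|\partial^\nu A_j(k)|\le C_\nu|k|^{-|\nu|}\min(\eta/|k|,\rho/k^2).
\]
Let $\Xi$ be the kernel of $ikA\widehat K$, and let $q_A=-\rho^{-1}\Xi*K$. We decompose the multiplier into $\cO(\lambda)$ dyadic pieces. Up to translations, the piece with $|k|\sim1/s$ has a kernel bounded by $C\min(\eta,\rho s)s^{-3}(1+|y|/s)^{-4}$. Hence, uniformly in $z$,
\begin{equation}\label{eq:Xi}
\|\Xi\|_1\le C\lambda\eta,\qquad\|\Xi\|_\infty\le C\rho r^{-2},\qquad
\sup_x\int\frac{|\Xi(y)|}{|x-y|}dy\le C\lambda\rho .
\end{equation}
The same bounds hold for $\rho q_A$.

\begin{lemma}\label{lm:long}
For admissible $A$ and $b=-\Xi*\zeta_<$,
\begin{align*}
\cJ(b)={}&\frac1\rho\int A\widehat m\big[k^2-2e_0(1-\widehat m)\big]\dk
-\langle\zeta,k^2A\zeta_<\rangle-\langle\zeta_<,k^2A^2\widehat m\,\zeta_<\rangle\\
&+\cO\big(\rho\eta\vt^{1/2}+\rho\sqrt{\eta\vt}\,\|\zeta_>\|\big).
\end{align*}
\end{lemma}

\begin{proof}
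{\it The divergence.} Differentiating the argument of $b$ gives $-\langle\zeta,k^2A\zeta_<\rangle$. Differentiating the configuration gives
\[
\frac1{\rho N}\,\bE\sum_i\int(\Xi\cdot\nabla K)(X_i-y)\,\one(|\zeta(y)|<\theta)\,dy .
\]
Without the indicator, this equals $\rho^{-1}\int k^2A\widehat m\,dk/(2\pi)^3$. By \eqref{eq:Xi}, Cauchy-Schwarz and Chebyshev's inequality, removing the indicator costs at most $Cr^{-3}\sqrt\vs/\theta\le C\rho\eta\vt^{1/2}$.

\smallskip
{\it The square.} The Fourier support of $|b|^2$ lies in $|k|\le4/r$. Let $\zeta^*$ be the field $\zeta$ with $r$ replaced by $r/4$. Then
\[
\frac1N\bE\sum_i|b(X_i)|^2=\langle\zeta_<,k^2A^2\widehat m\,\zeta_<\rangle+\langle\zeta^*,|b|^2\rangle .
\]
We have $|b|\le C\lambda\eta\theta$ and $\|b\|\le C\eta\sqrt\vs$. The last term is therefore $\cO(\lambda\rho\theta\vs)=\cO(\rho\eta\vt)$.

\smallskip
{\it The cross term, linear part.} We write $b=\sum_jq_A(\cdot-X_j)+\Xi*\zeta_>$. The first summand contributes $-2\rho\int q\cdot q_A\,g_2-2\cT(q_A)$. By \eqref{eq:q}, \eqref{eq:rough} and \eqref{eq:Xi}, up to an error $\cO(\rho r^{-2}(\lambda+r\eta^{1-\beta}))$,
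\[
\rho\int q\cdot q_A\,g_2=\rho\int q_0\cdot q_A=\frac{e_0}\rho\int A\widehat m(1-\widehat m)\dk .
\]
Since $q_A$ is odd, we may subtract $g_2(x)$ from $g_3(0,x,y)$ in $\cT(q_A)$. By \eqref{eq:cluster} and \eqref{eq:rough}, the difference $d(x,y)$ satisfies
\[
|d|\le C\big(|y|^{-1}+|x-y|^{-1}+\eta^{1-\beta}\big),\qquad\text{so that}\quad
\int|q_A(y)||d(x,y)|dy\le C\lambda\eta^{-\beta}.
\]
The region $|x|>2R$ thus contributes $\cO(\rho^2r\lambda\eta^{-\beta})$. For $|x|\le2R$ we also have $|d|\le Cf(x)^2$, hence $|d|\le Cf(x)|d|^{1/2}$. By Cauchy-Schwarz in $y$, this region contributes $\cO(\rho^2\lambda\eta^{-(1+\beta)/2})$. All these errors are $\cO(\rho\eta\vt^{1/2})$.

\smallskip
{\it The cross term, remainder.} Write $\Xi*\zeta_>=K*\tilde b$ with $\tilde b=\nabla A\zeta_>$. Then $\nabla\tilde b$ has mean zero, and $\|\nabla\tilde b\|\le C\rho\|\zeta_>\|$. Put $X_{ij}=X_i-X_j$ and symmetrize in $i,j$. We obtain $N^{-1}\bE\sum_iQ_i\cdot(K*\tilde b)(X_i)=\langle\Sigma,\nabla\tilde b\rangle$, with the matrix field
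\[
\Sigma(y)=\frac1{2\rho}\sum_{i\ne j}q(X_{ij})\otimes X_{ij}\int_0^1K(y-X_j-tX_{ij})\,dt .
\]
It remains to bound the variance of $\Sigma(0)$ by $C\rho r=C\eta\vt$. Each entry has the form $\rho^{-1}\sum_{i\ne j}F(X_i,X_j)$, with $F$ symmetric and
\[
f(x-y)|F(x,y)|\le Cr^{-3}(1+|x-y|)^{-1}\big(1+(|x|+|y|)/r\big)^{-10}.
\]
Its variance equals
\[
2\int F^2g_2+4\rho\int F(x,y)F(x,y')g_3+\rho^2\int(F\otimes F)(g_4-g_2\otimes g_2).
\]
By Prop.~\ref{prop:apri}, the first two terms are $\cO(r^{-2})$ and $\cO(\rho r)$. In the third, the region where one of the two pairs has distance at most $2R$ gives $\cO(\rho^2r^2)$. By \eqref{eq:cluster} and \eqref{eq:rough}, the rest gives $\cO(\rho^2r^3+\rho^2r^4\eta^{1-\beta})$. Each of these terms is $\cO(\rho r)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dens}}

Let $U=(1/S-1)/2$, so that $k^2U(1+U)=e_0$. We will use that
\[
\Pi(k):=k^2U^2=e_0-k^2U=\int_0^{4e_0}\frac{\sqrt{t(4e_0-t)}}{2\pi(k^2+t)}\,dt .
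\]
Hence $\Pi$ has a non-negative kernel, with integral $\Pi(0)=e_0$. Since $|\zeta_<|\le\theta$ and $\zeta_<\zeta_>=\theta|\zeta_>|$, it follows that
\begin{equation}\label{eq:pos}
e_0\|\zeta\|^2-\langle\zeta,k^2U\zeta_<\rangle-\langle\zeta_<,\Pi\zeta_<\rangle
=e_0\langle\zeta,\zeta_>\rangle+\langle\zeta_>,\Pi\zeta_<\rangle\ \ge\ e_0\|\zeta_>\|^2 .
\end{equation}

Let $k_0$ be $\eta\vt^4$ or $4\eta\vt^4$. We choose $A=A_0=(1-\chi(k/k_0))U$, and call the resulting vector field $b_0$. In the first two terms of Lemma \ref{lm:long} we can replace $A_0$ by $U$, at the cost $\cO(\eta k_0\vs)=\cO(\rho\eta\vt)$. In the third term we use
\[
-k^2A_0^2\widehat m\ \ge\ -\Pi+\Pi(1-\widehat m)+\tfrac12e_0\one_0,\qquad\one_0=\one(|k|\le k_0).
\]
The multiplier $\Pi(1-\widehat m)$ is bounded by $C\rho\vt^2$. The kernel of $\Pi(1-\widehat m)\widehat m$ is bounded by $C\rho\vt^2r^{-3}(1+|x|/r)^{-4}$. With \eqref{eq:var} and \eqref{eq:rough}, we deduce
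\[
\langle\zeta_<,\Pi(1-\widehat m)\zeta_<\rangle=\frac1\rho\int\Pi(1-\widehat m)\widehat m\dk+\cO\big(\rho\eta\vt+\rho\sqrt{\eta\vt}\|\zeta_>\|\big).
\]
Together with $c_0$, the explicit integrals add up to
\[
\frac1\rho\int\Big[\widehat m\Big(k^2U-e_0+\frac{e_0^2}{k^2}\Big)+\widehat m(1-\widehat m)\frac{\Pi^2}{k^2}\Big]\dk=e_{\rm LHY}-e_0+\cO(\rho\eta\vt).
\]
Indeed, with $\widehat m$ replaced by $1$ this is the Lee-Huang-Yang integral, and the integrand is $\cO(\rho^3|k|^{-4})$ for $|k|\ge1/r$.

We now insert Lemmas \ref{lm:short} and \ref{lm:long} into \eqref{eq:square}, apply \eqref{eq:pos}, and absorb the error linear in $\|\zeta_>\|$. The result is
\begin{equation}\label{eq:coercive}
\frac{E_N}N\ge e_{\rm LHY}+I(b_0)+\frac{e_0}2\|\zeta_>\|^2+\frac{e_0}2\|\one_0\zeta_<\|^2-C\rho\eta\vt^{1/2}.
\end{equation}
Comparison with \eqref{eq:upper} gives
\begin{equation}\label{eq:small}
\rho^{-1}I(b_0)+\|\zeta_>\|^2+\|\one_0\zeta\|^2\le C\eta\vt^{1/2}.
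\end{equation}
Let $j\ge3$. Since all moments are bounded, $\bE|\zeta|^j\le C\theta\|\zeta\|^2+C\vt^{-1/6}\|\zeta_>\|^2$, up to a negligible term. This proves \eqref{eq:third}.

For \eqref{eq:cov} we need two scales. We put a prime on all objects at the scale of the statement, and we use the unprimed ones for $\vt=(\vt')^{16}$. Then $\zeta'=K'*\zeta$. With $k_0=\eta\vt^4$, let
\[
\Theta(k)=\cos(k\cdot z)\,\widehat m'(k)\big(1-\chi(k/2k_0)\big),\qquad\tilde A=e_0S\Theta/k^2 .
\]
The multiplier $A=A_0+t\tilde A$, with $t=\pm\vt^{1/4}$, is admissible. On the support of $\tilde A$ we have $A_0=U$ and $\widehat m=1$. Thus Lemma \ref{lm:long} produces the additional terms
\[
\frac t\rho\int k^2\tilde A\dk-t\langle\zeta,k^2\tilde A\zeta_<\rangle-2t\langle\zeta_<,k^2U\tilde A\zeta_<\rangle-t^2\langle\zeta_<,k^2\tilde A^2\zeta_<\rangle .
\]
All three multipliers are bounded by $C\rho$ and supported in $|k|\le2/r'$. The part of $\zeta$ with such momenta has squared norm at most $C\vs'$. Using \eqref{eq:small} and $k^2(1+2U)\tilde A=e_0\Theta$, we rewrite the additional terms as
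\[
te_0\Big[\frac1\rho\int\Theta S\dk-\langle\zeta,\Theta\zeta\rangle\Big]+\cO(\rho\vt^{1/2}\vs').
\]
We repeat the derivation of \eqref{eq:coercive} and compare with \eqref{eq:upper}, for both signs of $t$. This shows that the bracket is $\cO(\vt^{1/4}\vs')=\cO(\eta\vt')$. Finally, the cutoff at small momenta in $\Theta$ can be removed by \eqref{eq:small}, applied with $k_0=4\eta\vt^4$. Since $\bE\zeta'(z)\zeta'(0)=\langle\zeta,\cos(k\cdot z)\widehat m'\zeta\rangle$, this proves \eqref{eq:cov}.

\section{Off-diagonal terms: proof of Theorem \ref{thm:phase}}\label{sec:phase}

In this section, $\|\cdot\|$ applied to a vector denotes its $L^2$ norm. We keep $\alpha\le\alpha_*$ for the scale $r$ entering $q$ and $b$. The amplitudes $\overline\Phi_n$ are smeared with $K'$, at a scale $r'$. We first take $r'=r$, and later $\vt=(\vt')^{16}$.

\subsection{Control of the gradient}

Let $Q(z)=\sum_jq(z-X_j)$. By translation invariance,
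\begin{equation}\label{eq:grad}
\|\nabla\Phi_1(z)-(Q(z)+b(z))\Phi_1(z)\|^2=I(b),
\end{equation}
where $b$ is evaluated on the configuration including $z$. For $Y=\int K'(x-z)Q(z)\Phi_1(z)dz$ we claim that
\begin{equation}\label{eq:Y}
\|Y\|^2\le C\rho\big(r^2/r'^3+\lambda\eta\vt+\vt^2\Delta_3(1)\big).
\end{equation}
In fact, $\|Y\|^2$ is the integral of $K'(x-z)K'(x-z')$ against
\[
\rho\int q(z-u)\cdot q(z'-u)\gamma_2(z,u;z',u)\,du+\rho^2\iint q(z-u)\cdot q(z'-u')\gamma_3(z,u,u';z',u,u')\,dudu' .
\]
By Cauchy-Schwarz and Prop.~\ref{prop:apri}, the density matrices supply one factor $f$ for each $q$. By \eqref{eq:q}, the first term contributes $\cO(\rho r^2/r'^3)$. In the second, the region $|z-z'|>1/\eta$ is negligible. We then argue as for $\cT(q)$ in Lemma \ref{lm:short}. The region where an argument of $q$ has length at most $2R$ gives $\cO(\rho^2r)$. Elsewhere we subtract $1$ from $\gamma_3$ and obtain $\cO(\rho^2\lambda r+\rho^2r^2\Delta_3(1))$. This shows \eqref{eq:Y}.

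To pass from one to $n$ particles, we use the map
\[
\mathcal A\Omega=\Big(\frac{(N-1)!}{\rho^{n-1}(N-n)!}\Big)^{1/2}\int\prod_{i=2}^nK'(x_i-z_i)\,\Omega(z_2,\dots,z_n,\cdot)\,dz ,
\]
for which $\mathcal A\overline\Phi_1(x_1)=\overline\Phi_n(x)$. For symmetric $\Omega$, Cauchy-Schwarz gives $\|\mathcal A\Omega\|^2\le C\int\mathcal W|\Omega|^2$, with $\mathcal W=\prod_{i\ge2}\rho^{-1}\sum_j|K'(x_i-X_j)|$. By Prop.~\ref{prop:apri}, all moments of $\mathcal W$ with respect to $\Phi_1(z)^2$ are bounded. Suppose that $|\Omega|\le\int h(z)\Phi_1(z)dz$ with $\|h\|_1\le C$. Then, for every $\beta>0$ and up to a negligible term,
\begin{equation}\label{eq:A}
\|\mathcal A\Omega\|^2\le C\eta^{-\beta}\|\Omega\|^2 .
\end{equation}

Take first $r'=r$ and $b=0$, and put $\Gamma=\rho^{-1}\|\nabla\overline\Phi_1\|^2$. From \eqref{eq:first}, \eqref{eq:grad} and \eqref{eq:Y},
\[
\Gamma\le C\vs+C\vt^2D_3(1).
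\]
Next, apply \eqref{eq:A} to $\Omega=\nabla\overline\Phi_1$, and integrate the gradient from $y$ to $x$. With \eqref{eq:Goff} and \eqref{eq:first}, we get
\[
D_n(M)\le C\eta\vt^{-4}+C\vt^{-1}\Gamma .
\]
Together, these two bounds imply $\Gamma\le C\vs$ and $D_n(M)\le C\eta\vt^{-4}$. This is the first claim of Theorem \ref{thm:phase}. As in \eqref{eq:rough}, it follows that
\begin{equation}\label{eq:rough2}
\Delta_n(M)\le C\eta^{1-\beta}\qquad\text{for every }\beta>0 .
\end{equation}

\subsection{Proof of \eqref{eq:phase}}

Let now $r'$ be the scale of the statement, $\vt=(\vt')^{16}$, $\beta=\alpha/10$ and $b=b_0$. By \eqref{eq:small}, \eqref{eq:grad}, \eqref{eq:Y} and \eqref{eq:rough2}, the vector
\[
\Omega=\nabla\overline\Phi_1(x_1)-\int K'(x_1-z)b_0(z)\Phi_1(z)\,dz
\]
satisfies $\|\Omega\|^2\le C\rho\eta\vt^{1/2}$. Applying \eqref{eq:A}, we find in norm
\begin{equation}\label{eq:gradn}
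\nabla_i\overline\Phi_n(x)=\int K'^{\otimes n}(x-z)\,b_0(z_i)\Phi_n(z)\,dz+\cO(\eta^{3/2}\vt^{1/5}).
\end{equation}
By \eqref{eq:Xi}, moving one particle changes $b_0$ by at most $Cr^{-2}$. This is smaller than the error in \eqref{eq:gradn}.

Fix $x,y$, and let $z^0_i$ be independent and uniformly distributed in the balls of radius $1/\eta$ around the $x_i$. For $z$ within $\cO(1/\eta)$ of $x$, \eqref{eq:rough2} gives
\[
\|\Phi_n(z)-\Phi_n(z^0)\|^2\le(\ph_n(z)-\ph_n(z^0))^2+C\eta^{1-\beta}.
\]
After integration over $z$ and $z^0$, the first term on the right is $\cO(r'^{-2})$. Recall that $|b_0|\le C\lambda\eta\theta$. We may therefore replace $\Phi_n(z)$ by $\Phi_n(z^0)$ in \eqref{eq:gradn}, and evaluate $b_0$ on the configuration including $z^0$. The error keeps its size, in mean square over $z^0$. Integrating along the segment from $y$ to $x$, we arrive at
\begin{equation}\label{eq:Z}
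\|\overline\Phi_n(x)-\overline\Phi_n(y)\|=\big(\bE[\mathcal U\cZ^2]\big)^{1/2}+\cO(\eta^{1/2}\vt^{1/5}),
\qquad\cZ=\sum_i\int_{y_i}^{x_i}(K'*b_0)\cdot dl .
\end{equation}
Here $\mathcal U=\rho^{-n}\sum\prod_i\mu_i(X_{j_i})$, where $\mu_i$ is the density of $z_i^0$ and the sum runs over distinct labels.

Expanding in coincidences and using \eqref{eq:rough}, we find $\bE(\mathcal U-1)^2\le C\eta^{1-\beta}$. Moreover $\cZ=\int J\,(K'*\zeta_<)$, where $J$ is a sum of line integrals of $-\Xi$. It satisfies
\[
\|J\|_1\le C\lambda,\qquad|\widehat J(k)|=A_0\widehat K\,\Big|\sum_i\big(e^{ik\cdot x_i}-e^{ik\cdot y_i}\big)\Big| .
\]
In particular, $|\cZ|\le C\lambda\theta$ and $\bE\cZ^2\le C\lambda^2\vs$. By Cauchy-Schwarz, $\bE[\mathcal U\cZ^2]=\bE\cZ^2+\cO(\eta\vt)$.

By \eqref{eq:small}, replacing $K'*\zeta_<$ by $\zeta'$ changes $\cZ$ by $\cO(\lambda\eta^{1/2}\vt^{1/4})$ in $L^2$. By \eqref{eq:cov},
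\[
\bE\Big(\int J\zeta'\Big)^2=\frac1\rho\int|\widehat J|^2\,\widehat m'S\dk+\cO(\lambda^2\eta\vt')=\mathcal P_n(x;y)+\cO(\lambda^2\eta\vt').
\]
To remove the cutoffs in the last step, we used $U^2S=\mathsf n$ and $\mathsf n(k)\le C\min(\eta/|k|,\rho^2/|k|^4)$. Since $\mathcal P_n=\cO(\eta)$, squaring \eqref{eq:Z} gives \eqref{eq:phase}.

\appendix
\section{A-priori bounds: proof of Proposition \ref{prop:apri}}\label{app}

To add a particle at $x$ to the $j$-particle ground state, we multiply by a function of the distance from $x$ to the nearest particle, as in \cite{Dy}. We take this function to be $0$ on $[0,R]$, $1$ beyond $2R$, and linear in between. The product has squared norm at least $L^3-Cj\ge L^3/2$, and the additional kinetic energy is at most $Cj$. Hence $E_{j+1}-E_j\le C\rho$.

Next we bound the local number of particles. We use the Lieb-Yngvason bound in a finite box \cite[Theorem 2.4]{LSSY}. It states that $j$ particles in a Neumann cube of side $\ell$ have energy at least $4\pi\fa j^2\ell^{-3}(1-CY^{1/17})$, provided that $Y=4\pi j\fa^3/3\ell^3$ is small and $\ell/\fa>CY^{-6/17}$.

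Divide $\Lambda$ into cubes of side $\ell\in[1/\eta,2/\eta]$. Fix a large constant $B$ and let $j_0=\lceil B\rho\ell^3\rceil$. For small $\rho$ the bound applies to $j_0$ particles. By superadditivity, any number $j$ of particles in a cube then has energy at least $\pi\fa B\rho(j-j_0)$.

Let $w(x)=e^{-\eta|x|}$, $\cN=\sum_iw(X_i)$ and $F_i=w(X_i)^{1/2}\cN^{s/2}$, for an integer $s\ge0$. We have
\[
\langle F_i\Psi,(H_N-E_N)F_i\Psi\rangle=\bE|\nabla F_i|^2,\qquad
H_N-E_N\ge-\Delta_i+\sum_{j\ne i}V(X_i-X_j)-C\rho .
\]
We sum over $i$ and use $|\nabla w|\le\eta w$. With $\Psi_s=\cN^{s/2}\Psi$, this gives
\[
\sum_i\int w(X_i)\Big[|\nabla_i\Psi_s|^2+\sum_{j\ne i}V(X_i-X_j)\Psi_s^2\Big]\le C\rho\,\bE\cN^{s+1}+C_s\rho\,\bE\cN^s .
\]
On each cube, $w$ varies by a bounded factor. By Neumann bracketing, the left side is at least $cB\rho\,\bE\cN^{s+1}-C_B\rho\eta^{-1}\bE\cN^s$, with $c>0$ independent of $B$. Choosing $B$ large, we obtain by induction $\bE\cN^s\le C_s\eta^{-s}$.

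Finally, the kernel of $e^{-tH_N}$ is bounded by that of $e^{-tH_n}\otimes e^{-tH_{N-n}}$. Therefore
\begin{equation}\label{eq:sub}
\sqrt{g_n}\le e^{t(E_N-E_{N-n})}e^{-tH_n}\sqrt{g_n}\le e^{Cn\rho t}e^{-tH_n}\sqrt{g_n}.
\end{equation}
For $t=1/\rho$, the free one-particle heat kernel is at most $C\eta^3w$. By Jensen's and H\"older's inequalities, $g_n\le C\eta^{3n}\rho^{-n}\bE\cN^n\le C$.

If $R_0=0$, this completes the proof, since $f\ge c$. If $R_0>0$, we use \eqref{eq:sub} again, with $t=1$. The probability that the pair $i,j$ avoids the hard core up to time $1$ is at most $C\min(1,(|x_i-x_j|-R_0)_+)\le Cf(x_i-x_j)$. Hence $g_n\le Cf(x_i-x_j)^2$.

\end{document}
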